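\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\di}{div}
\newcommand{\pa}{\partial}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\tn}{\widetilde\nabla}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\BR}{\mathbf{R}}
\newcommand{\Bz}{\mathbf{z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ez}{{}_0E}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
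\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\te}{\theta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ph}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\De}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\Si}{\Sigma}
\numberwithin{equation}{section}

\begin{document}
\title[Ricci flow with Dirichlet boundary condition]
{Ricci flow with Dirichlet boundary condition: well-posedness and ill-posedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Ricci flow on a compact manifold of dimension at least three
when the metric $\ga$ induced on the boundary is prescribed.
In DeTurck's gauge this problem violates the Lopatinskii--Shapiro condition.
We prove that it nevertheless has a unique short-time solution if $H\ga-A$ is initially positive definite,
where $A$ and $H$ are the second fundamental form and the mean curvature of the boundary.
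If this tensor has a negative eigenvalue at some point, then the linearized problem has no solution for generic smooth data,
and Lipschitz dependence on the data fails.
The existence proof rests on $\CR$-bounded solution operators for a half-space problem with a dynamic boundary condition,
which we present in a form similar to the one that Saito (2017) used for compressible fluids of Korteweg type.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Problem}
Let $M$ be a smooth compact manifold of dimension $n\geq3$ with boundary $\Si$,
and let $h^\top$ denote the pull-back to $\Si$ of a covariant tensor $h$.
We study the Dirichlet problem for the Ricci flow:
\begin{equation}\label{RF}
\left\{\begin{aligned}
\pa_t g&=-2\Ric(g) && \text{in $(0,T)\times M$,}\\
g^\top&=\ga && \text{on $(0,T)\times\Si$,}\\
g|_{t=0}&=g_0 && \text{in $M$.}
\end{aligned}\right.
\end{equation}

The data are a smooth metric $g_0$ on $M$ and a smooth family $\ga(t)$, $0\leq t\leq1$, of metrics on $\Si$
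with $\ga(0)=g_0^\top$. No other compatibility condition is imposed, so that $\ga(t)\equiv g_0^\top$ is always allowed.
For a metric $g$ with outer unit normal $\nu$, and for $X,Y$ tangent to $\Si$, we set
\begin{equation*}
A(X,Y)=\ip{\nabla_X\nu}{Y},\qquad H=\tr A,\qquad \Pi(g)=Hg^\top-A.
\end{equation*}
The eigenvalues of $\Pi$ are the sums of $n-2$ of the $n-1$ principal curvatures.
Thus $\Pi>0$ for every strictly convex boundary, and for $n=3$ the two conditions are equivalent.

We review what is known.
On closed manifolds, short-time existence and uniqueness are due to Hamilton \cite{Ham82}
and, by reduction to a parabolic system, to DeTurck \cite{DeT83}.
In the presence of a boundary, Shen \cite{She96} treated umbilic boundaries and Pulemotov \cite{Pul13} prescribed the mean curvature.
Gianniotis \cite{Gia16} prescribed the conformal class of $g^\top$ together with the mean curvature.
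He obtained existence for general initial metrics, and uniqueness under further compatibility conditions.
Chow \cite{Cho22} constructed flows whose boundary becomes umbilic instantly,
and Jouttij\"arvi \cite{Jou24} studied a variational variant of the conditions of Gianniotis.

None of these results prescribes the induced metric.
That condition is the one imposed on a gravitating system in a cavity,
and Headrick and Wiseman \cite{HW06} studied \eqref{RF} numerically for this reason, within a class of symmetric metrics.
For $n=2$ the flow is conformal and \eqref{RF} is a scalar Dirichlet problem.
For $n\geq3$ and without symmetry, the solvability of \eqref{RF} has to our knowledge remained open.

The obstruction was found for the Einstein operator by Avramidi and Esposito \cite{AE99} and by Anderson \cite{And08}.
In the flat half-space $\{(x,y)\in\BR^{n-1}\times\BR\mid y>0\}$, the linearized problem in DeTurck's gauge is the heat equation for a symmetric tensor $h$,
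with $h^\top=0$ and $\di h-\frac12 d\tr h=0$ on the boundary.
For $h=\wh h\,e^{\la t+i\xi\cdot x-\om y}$ with $\om=\sqrt{\la+|\xi|^2}$, the boundary conditions become
\begin{equation}\label{degenerate}
\wh h_{ab}=0,\qquad \wh h_{ya}=-\frac{i\xi_a}{2\om}\wh h_{yy},\qquad \frac{\la}{2\om}\wh h_{yy}=0.
\end{equation}
So the Lopatinskii determinant contains the factor $\la$ and vanishes at $\la=0$ for every $\xi\neq0$.
The closest positive results concern the Einstein equations.
Witten \cite{Wit21} observed, by means of the Gauss equation, that the linearized Riemannian Dirichlet problem
has a finite-dimensional kernel modulo gauge when $\Pi$ is definite, of either sign.
An and Anderson \cite{AA25} proved well-posedness of the Lorentzian Dirichlet problem under a convexity-type assumption on the same tensor.

Our half-space analysis has a parallel in fluid mechanics.
In Saito's work \cite{Sai17} on fluids of Korteweg type, the density obeys an equation of first order in time and is eliminated,
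and the Lopatinskii determinant also contains a factor $\la$.
He cancels this factor, shows by an energy identity that the remaining one has no zeros for $\Re\la\geq0$,
and turns the resulting symbol estimates into $\CR$-bounded solution operators.
We present our symbol estimates in the same form.
Here a loose analogue of the density is the logarithm $u$ of the squared lapse of the boundary.
The Gauss equation yields an equation of first order in time for $u$, which we impose in place of the degenerate condition in \eqref{degenerate}.
The factor $\la$ is thereby replaced with
\begin{equation}\label{symbol}
\la+\frac{2\Pi(\xi,\xi)}{\sqrt{\la+|\xi|^2}}.
\end{equation}
If $\Pi>0$, an energy identity bounds this symbol from below, and no derivatives are lost.
If $\Pi(\xi,\xi)<0$, it has a positive zero of size $|\xi|$.

\subsection{Main results}
We fix $p\in(n+2,\infty)$ and set, for tensor fields of any type,
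\begin{equation*}
E_T=W_p^1(0,T;L_p(M))\cap L_p(0,T;W_p^2(M)).
\end{equation*}
Elements of $E_T$ and their first spatial derivatives are H\"older continuous on $[0,T]\times M$.
A \emph{solution} of \eqref{RF} is a family of metrics $g\in E_T$ that satisfies the first equation almost everywhere
and the other two everywhere.

\begin{theo}[Case $\Pi>0$]\label{theo1}
Assume that $\Pi(g_0)$ is positive definite on $\Si$. Then there is $T>0$ with the following properties.
\begin{enumerate}[$(1)$]
\item
Problem \eqref{RF} has a solution $g\in E_T$. Every solution in $E_{T'}$, $0<T'\leq T$, is a restriction of $g$.
\item
The solution is smooth on $[0,T]\times(M\setminus\Si)$.
There is a $C^3$ diffeomorphism $\Psi$ of $M$, independent of $t$ and equal to the identity on $\Si$,
such that $\Psi^*g$ is smooth on $(0,T]\times M$.
\item
Let $\ka(t)$ be a smooth family of symmetric $2$-tensors on $\Si$ with $\ka(0)=0$.
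For small $|s|$, problem \eqref{RF} with data $(g_0,\ga+s\ka)$ has a solution $g^s\in E_T$, and $\|g^s-g\|_{E_T}=O(|s|)$.
\end{enumerate}
\end{theo}

For the converse, let $g$ be a smooth Ricci flow on $[0,T_0]\times M$ with $g(0)=g_0$, and let $\ga=g^\top$.
Such a flow exists for every $g_0$, because $g_0$ can be extended to a closed manifold.
The linearization of \eqref{RF} at $g$ is
\begin{equation}\label{LRF}
\pa_th=-2D\Ric_g(h),\qquad h^\top=\ka,\qquad h|_{t=0}=0.
\end{equation}
Let $\CK$ be the Fr\'echet space of smooth families $\ka(t)$, $0\leq t\leq T_0$, of symmetric $2$-tensors on $\Si$
that vanish to infinite order at $t=0$. These data satisfy the compatibility conditions of all orders.

\begin{theo}[Case $\Pi\not\geq0$]\label{theo2}
Assume that $\Pi(g_0)$ has a negative eigenvalue at some point of $\Si$.
Then the following holds for every $\ka$ in a residual subset of $\CK$ and every $T\in(0,T_0]$.
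\begin{enumerate}[$(1)$]
\item
Problem \eqref{LRF} has no solution in $E_T$.
\item
There are no numbers $s_i\to0$, $s_i\neq0$, and solutions $g^i\in E_T$ of \eqref{RF} with data $(g_0,\ga+s_i\ka)$
such that $\|g^i-g\|_{E_T}=O(|s_i|)$.
\end{enumerate}
\end{theo}

\begin{rema}
\begin{enumerate}[(1)]
\item
Theorem \ref{theo1} concerns the Ricci flow itself. Neither the initial condition nor uniqueness is understood modulo diffeomorphisms.
\item
Theorem \ref{theo2} shows that Theorem \ref{theo1}\,(3) fails as soon as $\Pi(g_0)$ has a negative direction.
It does not assert non-existence for the nonlinear problem.
The borderline case, where $\Pi(g_0)$ is nonnegative but somewhere degenerate, is not decided here.
\end{enumerate}
\end{rema}

Section \ref{sec:red} derives the dynamic boundary condition and an extended system that contains it.
Section \ref{sec:half} solves the corresponding half-space problem.
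In Section \ref{sec:tec} we solve the extended system and prove that its solution is smooth for $t>0$.
Theorems \ref{theo1} and \ref{theo2} are proved in Sections \ref{sec:proof1} and \ref{sec:proof2}.

\section{Reduction to an extended system}\label{sec:red}
\subsection{A dynamic boundary condition}
Let $\tn$ be the Levi-Civita connection of $g_0$, let $\De_0=g_0^{ij}\tn_i\tn_j$, and let $y$ be the $g_0$-distance to $\Si$.
\emph{Boundary coordinates} are coordinates $(x^1,\dots,x^{n-1},y)$ in which $g_0=dy^2+(g_0)_{ab}\,dx^adx^b$.
The indices $a,b$ are always tangential, and $\pa$ stands for any spatial coordinate derivative.

Geometric objects without a mark belong to $g$. We write $X^\top=g(X,\cdot)^\top$ for a vector field $X$, and $L_X$ for the Lie derivative. Set
\begin{equation*}
S=\nabla-\tn,\qquad W=W(g)=g^{ij}S_{ij},\qquad \beta h=\big(\di h-\tfrac12d\tr h\big)^\sharp .
\end{equation*}
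With $\dot g=\pa_tg$ and $\dot g^{ij}=g^{ik}g^{jl}\dot g_{kl}$, we have the standard identities
\begin{gather}
-2\Ric+L_Wg=g^{ij}\tn_i\tn_jg+Q(x,g,\tn g),\label{deturck}\\
\pa_tW=\beta\dot g-\dot g^{ij}S_{ij},\qquad \beta\Ric=0,\qquad \beta L_Xg=\De X+\Ric(X),\label{bianchi}
\end{gather}
where $Q$ is smooth.
They persist, in the sense of distributions, for $g,X\in E_T$.
Indeed, in coordinates $\beta h$ is a sum of terms $\pa(F(g)h)$ and $F(g,\pa g)h$ with smooth $F$, so one can approximate $g$ and $X$ in $E_T$ by smooth fields.

On $\Si$ we put $\La h=h(\nu,\nu)-\tr h^\top$. The twice contracted Gauss equation reads
\begin{equation}\label{gauss}
\La\Ric=H^2-|A|^2-R_{g^\top},
\end{equation}
where $R$ is the scalar curvature. We also note that
\begin{equation}\label{lie}
\La L_Xg=2\ip{\nabla_\nu X}{\nu}-2H\ip{X}{\nu}\qquad\text{if $X^\top=0$.}
\end{equation}
For a family of metrics with $g^\top=\ga$, define
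\begin{equation*}
K(g)=\tr_\ga\pa_t\ga-2\big(H^2-|A|^2-R_\ga\big).
\end{equation*}
Since $\ga$ is given, $K(g)$ is a smooth function of $(t,x,g,\pa g)$.

\begin{lemm}\label{lemm:gauss}
Let $g\in E_T$ satisfy $\pa_tg=-2\Ric+L_Wg$, $g^\top=\ga$, and $W^\top=0$.
Assume that $\nabla W$ is continuous on $(0,T)\times M$.
Then $u=-\log|dy|_g^2$ satisfies, in the sense of distributions,
\begin{equation*}
\pa_tu=K(g)+2\ip{\nabla_\nu W}{\nu}-2H\ip{W}{\nu}\qquad\text{on $(0,T)\times\Si$.}
\end{equation*}
\end{lemm}

\begin{proof}
Define $\nu$, $A$, $H$, $\La$, and $g^\top$ on every level set of $y$ near $\Si$.
We have $\pa_tu=\dot g(\nu,\nu)$ and $\pa_t\log\det(g_{ab})=\tr\dot g^\top$.
Equation \eqref{gauss} is an algebraic identity between derivatives of $g$ of order at most two, so it holds almost everywhere. Hence
\begin{equation*}
\pa_t\big(u-\log\det(g_{ab})\big)=\La\dot g=-2\big(H^2-|A|^2-R_{g^\top}\big)+\La L_Wg
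\end{equation*}
almost everywhere near $\Si$.
The function $R_{g^\top}$ is a sum of continuous functions and tangential derivatives of continuous functions.
Both sides are therefore continuous in $y\geq0$ with values in the distributions in $(t,x)$.
We set $y=0$ and use \eqref{lie}.
\end{proof}

We want to solve the Ricci--DeTurck equation with $g^\top=\ga$ and $W=0$ on $\Si$.
We drop the condition $\ip{W}{\nu}=0$ and impose the equation of Lemma \ref{lemm:gauss} instead.
That equation contains $\nabla W$, which is of second order in $g$.
However, $W$ solves a heat equation by \eqref{bianchi}, and we introduce a new unknown $V$ that solves the same equation.
The result is the following \emph{extended system} for $(g,V,u)$:
\begin{equation}\label{ext}
\left\{\begin{aligned}
\pa_tg+2\Ric-L_Wg&=0 && \text{in $(0,T)\times M$,}\\
\pa_tV-\De V-\Ric(V)+\dot g^{ij}S_{ij}&=0 && \text{in $(0,T)\times M$,}\\
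-\log|dy|_g^2-u&=0 && \text{on $(0,T)\times\Si$,}\\
W^\top&=0 && \text{on $(0,T)\times\Si$,}\\
\pa_tu-K(g)-2\ip{\nabla_\nu V}{\nu}&=0 && \text{on $(0,T)\times\Si$,}\\
g^\top=\ga,\qquad V&=0 && \text{on $(0,T)\times\Si$,}\\
(g,V,u)|_{t=0}&=(g_0,0,0).
\end{aligned}\right.
\end{equation}
We shall see in Section \ref{sec:proof1} that $V=W$.

\subsection{Function spaces}
Let $0<T\leq1$, and set
\begin{equation*}
\ep=\frac{n+2}{2p}<\frac12,\qquad \de=\frac12-\ep,\qquad \Ez_T=\{h\in E_T\mid h(0)=0\}.
\end{equation*}
Let $D_T$ and $N_T$ consist of the functions on $(0,T)\times\Si$ whose extension by zero to $t<0$ lies in the Slobodeckij space
\begin{equation*}
W_p^{r/2}(-\infty,T;L_p(\Si))\cap L_p(-\infty,T;W_p^r(\Si)),
\end{equation*}
with $r=2-1/p$ and $r=1-1/p$, respectively. They carry the usual integral norm of this extension.
The same notation is used on the half-space $\BR^n_+$.

We use the following classical facts (see \cite[Chapters II and IV]{LSU68} and \cite[Chapter 6]{PS16}).
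All constants are independent of $T$, as one sees by reflecting functions across $t=T$.
\begin{enumerate}[(H1)]
\item
The traces $h\mapsto h|_\Si$ and $h\mapsto\pa h|_\Si$ are bounded from $\Ez_T$ to $D_T$ and to $N_T$.
\item
On $\BR^n_+$, the maps $h\mapsto(\pa_th-\De h,h|_{y=0})$ and $h\mapsto(\pa_th-\De h,\pa_yh|_{y=0})$
are isomorphisms from $\Ez_T$ onto $L_p\times D_T$ and onto $L_p\times N_T$.
The first statement also holds on $M$ for $\pa_t-g^{ij}\tn_i\tn_j$ with continuous $g$, plus lower-order terms with bounded coefficients.
\item
For $h\in\Ez_T$ and $j=0,1$, we have $|\pa^jh(t,x)|\leq Ct^{1-j/2-\ep}\|h\|_{E_T}$. Moreover,
$\|k\|_{L_\infty}+\|k\|_{L_p}\leq CT^\de\|k\|_{N_T}$ and $\|k\|_{N_T}\leq CT^\de\|k\|_{D_T}$.
\end{enumerate}
Leibniz's rule for derivatives and for differences then gives
\begin{gather}
\|k_1k_2\|\leq CT^\de\|k_1\|\|k_2\|\qquad\text{in $\Ez_T$ and in $N_T$,}\label{prod1}\\
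\|fk\|_{N_T}\leq C\big(\|f\|_{L_\infty}+T^\de\|f\|_{C^1}\big)\|k\|_{N_T}\qquad\text{for $f=f(x)$.}\label{prod2}
\end{gather}
If $F$ is smooth, the map $k\mapsto F(t,x,k)-F(0,x,0)$ is smooth on each of the algebras $\Ez_T$ and $N_T$ over $M$ and $\Si$,
and it is bounded on bounded sets uniformly in $T$.

Finally, with $h$ a symmetric $2$-tensor, $V$ a vector field, and $w$ a function on $\Si$, let
\begin{align*}
\EE_T&=\{\Bz=(h,V,w)\in\Ez_T\times\Ez_T\times D_T\mid h^\top=0,\ V|_\Si=0,\ \pa_tw\in N_T\},\\
\FF_T&=L_p((0,T)\times M)\times L_p((0,T)\times M)\times D_T\times N_T\times N_T.
\end{align*}
The norm of $\EE_T$ includes $\|\pa_tw\|_{N_T}$.
For $\Bz\in\EE_T$, the function $t\mapsto\|\Bz\|_{\EE_t}$ is continuous and nondecreasing, and it tends to $0$ as $t\to0$.

\section{Half-space problem}\label{sec:half}
Let $(\Pi^{ab})$ be a constant positive definite symmetric matrix, and write $\Pi(\xi)=\Pi^{ab}\xi_a\xi_b$.
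On $\BR^n_+$ we consider
\begin{equation}\label{model}
\left\{\begin{aligned}
\pa_th-\De h=f_1,\qquad \pa_tV-\De V&=f_2 && \text{for $y>0$,}\\
h_{yy}-w&=f_3 && \text{for $y=0$,}\\
\pa_yh_{ya}-\tfrac12\pa_ah_{yy}&=f_{4,a} && \text{for $y=0$,}\\
\pa_tw+4\Pi^{ab}\pa_ah_{yb}-2\Pi^{ab}\pa_yh_{ab}-2\pa_yV^y&=f_5 && \text{for $y=0$.}
\end{aligned}\right.
\end{equation}
The conditions $h_{ab}=0$ and $V=0$ for $y=0$ are part of the definition of $\EE_T$.

\begin{theo}\label{theo:half}
For each $f=(f_1,\dots,f_5)\in\FF_T$, problem \eqref{model} has exactly one solution $\Bz\in\EE_T$.
It satisfies $\|\Bz\|_{\EE_T}\leq C\|f\|_{\FF_T}$ with $C$ independent of $T\in(0,1]$.
\end{theo}

\subsection{Representation formulas of solutions}
For given $w\in D_T$, the first three lines of \eqref{model} are uniquely solvable by (H1) and (H2).
One solves Dirichlet problems for $V$, $h_{ab}$, $h_{yy}$, and then Neumann problems for $h_{ya}$.
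After subtracting the solution that belongs to $w=0$, we may assume that $f=(0,0,0,0,k)$ with $k\in N_T$.
Then $V=0$ and $h_{ab}=0$.

We apply the Laplace transform in $t$ and the Fourier transform in $x$, with dual variables $\Re\la\geq1$ and $\xi\in\BR^{n-1}$.
Let $\om=\sqrt{\la+|\xi|^2}$ with $\Re\om>0$. We find
\begin{equation}\label{repr}
\wh h_{yy}=\wh w\,e^{-\om y},\qquad \wh h_{ya}=-\frac{i\xi_a}{2}\,v,\qquad\text{where } v=\frac{\wh w}{\om}e^{-\om y}.
\end{equation}
The last line of \eqref{model} becomes
\begin{equation}\label{reduced}
\wh k=\la\wh w+2\Pi(\xi)v(0)=\frac{\ell}{\om}\,\wh w,\qquad \ell=\la\om+2\Pi(\xi).
\end{equation}
Therefore
\begin{equation}\label{mult}
\wh w=\om^{-1}m_1\wh k,\qquad \la\wh w=m_2\wh k,\qquad\text{where } m_1=\frac{\om^2}{\ell},\quad m_2=\frac{\la\om}{\ell}.
\end{equation}

\subsection{Analysis of symbols}
\begin{lemm}\label{lemm:symbol}
There is $c>0$ such that $|\ell|\geq c(|\la||\om|+|\xi|^2)$ for $\Re\la\geq1$ and $\xi\in\BR^{n-1}$.
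For $i=1,2$, $j=0,1$, and every multi-index $\al$,
\begin{equation}\label{mikhlin}
|\pa_\xi^\al(\la\pa_\la)^jm_i|\leq C_\al|\xi|^{-|\al|}\qquad(\Re\la\geq1,\ \xi\neq0).
\end{equation}
\end{lemm}

\begin{proof}
The function $v$ in \eqref{repr} solves $v''=\om^2v$ and $-v'(0)=\wh w$.
Integration by parts gives $\wh w\,\overline{v(0)}=\int_0^\infty(|v'|^2+\om^2|v|^2)\,dy$.
Multiplying \eqref{reduced} by the conjugate of $\wh w$, we obtain the energy identity
\begin{equation*}
\frac{\ell}{\om}|\wh w|^2=\la|\wh w|^2+2\Pi(\xi)\int_0^\infty\big(|v'|^2+(\overline\la+|\xi|^2)|v|^2\big)\,dy.
\end{equation*}
Each term on the right has nonnegative real part.
For $\wh w=1$ we have $\int_0^\infty|v'|^2dy=1/(2\Re\om)$, so $\Re(\ell/\om)\geq\Pi(\xi)/|\om|$.
It follows that $|\ell|\geq\Pi(\xi)$, and then $|\la\om|\leq|\ell|+2\Pi(\xi)\leq3|\ell|$. This is the first assertion.

For $\Re\la\geq1$, the number $|\om|^2$ is at least $1$ and is comparable to $|\la|+|\xi|^2$. Hence $|\om|^2\leq C|\ell|$.
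Also $|\pa_\xi^\al(\la\pa_\la)^j\om|\leq C_\al|\om||\xi|^{-|\al|}$.
Thus each of $q=\om^2$, $\la\om$, $\ell$ satisfies $|\pa_\xi^\al(\la\pa_\la)^jq|\leq C_\al|\ell||\xi|^{-|\al|}$,
and \eqref{mikhlin} follows from the quotient rule.
\end{proof}

\subsection{$\CR$-bounded solution operators}
A family of operators on a Banach space $X$ is called $\CR$-bounded if
$\|\sum r_jT_jf_j\|_{L_2(0,1;X)}\leq C\|\sum r_jf_j\|_{L_2(0,1;X)}$ for all finite choices of $T_j$ in the family and $f_j\in X$,
where $r_j$ are the Rademacher functions. We need two results.
\begin{enumerate}[(a)]
\item
Fourier multipliers whose symbols satisfy $|\pa_\xi^\al m|\leq C_\al|\xi|^{-|\al|}$ for all $\al$, with common constants,
form an $\CR$-bounded family on $L_p(\BR^{n-1})$ \cite[Theorem 3.3]{ES13}.
\item
If $M(\tau)$ is of class $C^1$ and $\{M(\tau),\tau M'(\tau)\mid\tau\neq0\}$ is $\CR$-bounded on $L_p(\BR^{n-1})$,
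then $M$ is a Fourier multiplier on $L_p(\BR;L_p(\BR^{n-1}))$ \cite[Theorem 3.4]{Wei01}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{theo:half}]
By \eqref{mikhlin}, (a), and (b) with $\la=1+i\tau$, the symbols $m_i$ define bounded operators $M_i$ on $e^tL_p(\BR\times\BR^{n-1})$.
The operators $e^{-t}M_ie^t$ commute with translations and derivatives, so they are bounded in the Slobodeckij norms as well.
Since $m_i$ is bounded and holomorphic for $\Re\la>1$, the Paley--Wiener theorem shows that $M_i$ is causal:
if $k=0$ for $t<t_0$, then $M_ik=0$ for $t<t_0$.
Extending $k$ by reflection across $t=T$, we see that $M_i$ is bounded on $N_T$, uniformly in $T$.

The symbol $\om^{-1}$ belongs to the Neumann-to-Dirichlet map of the heat equation, which is causal and bounded from $N_T$ to $D_T$ by (H1) and (H2).
Hence \eqref{mult} defines $w$ with $\|w\|_{D_T}+\|\pa_tw\|_{N_T}\leq C\|k\|_{N_T}$, and $h$ is recovered from $w$ by (H2).

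Suppose now that $\Bz$ solves \eqref{model} with $f=0$.
Extend $w$ beyond $T$ to a function of the same class with compact support in time, and define $h$ and $k$ for all $t>0$ by \eqref{repr} and \eqref{reduced}.
Then $k=0$ for $t<T$. By \eqref{mult} and causality, $w=0$ for $t<T$, and so $\Bz=0$.
\end{proof}

\section{Technical lemmas}\label{sec:tec}
In this section and the next one, we assume that $\Pi_0=\Pi(g_0)$ is positive definite.

\subsection{Solvability of the extended system}
Choose a smooth family $\bar g(t)$ of symmetric tensors with $\bar g(0)=g_0$ and $\bar g^\top=\ga$, and let $k_0=K(\bar g)|_{t=0}$.
For $\Bz=(h,V,w)\in\EE_T$, put
\begin{equation*}
g=\bar g+h,\qquad u=tk_0+w,
\end{equation*}
and let $\Phi(\Bz)$ be the list of the first five left-hand sides of \eqref{ext}.
For small $T$, the tensor $g$ is a metric whenever $\|\Bz\|_{\EE_T}<2$, by (H3).
The choice of $k_0$ makes all boundary components of $\Phi$ vanish at $t=0$.
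So $\Phi$ maps this ball smoothly into $\FF_T$, and \eqref{ext} is the equation $\Phi(\Bz)=0$.

Let $A'h$ be the derivative of $A$ with respect to the metric in the direction $h$.
If $h^\top=0$, the derivative of $H^2-|A|^2$ is $2\ip{\Pi}{A'h}$.
In boundary coordinates $A_{ab}=\Gamma^y_{ab}/|dy|$, and therefore at $g_0$
\begin{equation}\label{Aprime}
(A'h)_{ab}=\tfrac12(\pa_ah_{yb}+\pa_bh_{ya}-\pa_yh_{ab})+\text{terms of order zero}.
\end{equation}
With all geometric objects taken at $g_0$, we define $\CL:\EE_T\to\FF_T$ by
\begin{multline*}
\CL\Bz=\big(\pa_th-\De_0h,\ \pa_tV-\De_0V,\ h(\nu,\nu)-w,\ (\beta h)^\top,\\
\pa_tw+4\ip{\Pi_0}{A'h}-2\ip{\tn_\nu V}{\nu}\big).
\end{multline*}

\begin{lemm}\label{lemm:linear}
For all small $T$ the operator $\CL$ is invertible, and $\|\CL^{-1}\|\leq C_0$ with $C_0$ independent of $T$.
\end{lemm}

\begin{proof}
Fix a point of $\Si$ and boundary coordinates that are orthonormal at this point.
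By \eqref{Aprime}, the principal part of $\CL$, frozen at the point, is the operator in \eqref{model}.
Its third component has constant coefficients even before freezing.
By cutting off the difference between the coefficients and their frozen values, we obtain an operator on $\BR^n_+$
that equals the principal part of $\CL$ near the point,
and whose coefficients are as close as we wish in $L_\infty$ to those of \eqref{model}.
By Theorem \ref{theo:half}, \eqref{prod2}, and a Neumann series, it has a uniformly bounded inverse for small $T$.
At interior points we argue in the same way with the heat equation on $\BR^n$.

Select finitely many of these operators $\CL_j$, and smooth functions $\chi_j(x)$ supported in the corresponding neighborhoods with $\sum\chi_j^2=1$.
Put $\CS=\sum\chi_j\CL_j^{-1}\chi_j$.
The first two components of $\CL\chi_j-\chi_j\CL_j$ and of $\chi_j\CL-\CL_j\chi_j$ contain only spatial derivatives of $(h,V)$ of order at most one.
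The third component is zero, and the last two contain only $h|_\Si$.
By (H1) and (H3), these operators have norm $O(T^\de)$.
Thus $\CL\CS=I+O(T^\de)$ and $\CS\CL=I+O(T^\de)$.
\end{proof}

\begin{lemm}\label{lemm:nonlinear}
There is $T_*>0$ such that, for each $T\in(0,T_*]$, system \eqref{ext} has exactly one solution with $\Bz\in\EE_T$.
At this solution the derivative $D\Phi(\Bz):\EE_T\to\FF_T$ is invertible.
\end{lemm}

\begin{proof}
The components of $\Phi(0)$ are smooth and the last three vanish at $t=0$. Hence $\|\Phi(0)\|_{\FF_T}\to0$ as $T\to0$.
We claim that
\begin{equation}\label{small}
\|D\Phi(\Bz)\Bz'-\CL\Bz'\|_{\FF_T}\leq CT^\de\|\Bz'\|_{\EE_T}\qquad\text{if $\|\Bz\|_{\EE_T}\leq1$.}
\end{equation}
Write $\Bz'=(h',V',w')$.

By \eqref{deturck}, the first two components of $\Phi$ are affine in the top-order derivatives $\pa_tg$, $\pa^2g$, $\pa_tV$, $\pa^2V$,
with coefficients that are smooth in $(x,g,\pa g,V,\pa V)$.
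In the second component, $\pa_tg$ is multiplied by $S$ and $\pa^2g$ is multiplied by $V$, and both factors vanish at $t=0$.
So at $t=0$ the top-order coefficients are those of $\pa_t-\De_0$.
By (H3), each top-order derivative of $(h',V')$ in $D\Phi(\Bz)\Bz'-\CL\Bz'$ thus carries a factor that is $O(T^\de)$ in $L_\infty$.
Every other term is a function bounded in $L_p$ times a spatial derivative of $(h',V')$ of order at most one, and (H3) applies again.

The third component of the difference is the trace of $(F(x,g)-F(x,g_0))h'$ for a smooth $F$. It is estimated by \eqref{prod1} in $\Ez_T$.
The last two components are sums of terms $(F-F|_{t=0})k'$,
where $F$ is a smooth function of $(t,x,g,\pa g,\pa V)$ and $k'$ is the trace of $h'$, $\pa h'$, or $\pa V'$.
They are estimated by \eqref{prod1} in $N_T$. This proves \eqref{small}.

Choose $T_*$ so that $C_0CT^\de\leq1/2$ and $C_0\|\Phi(0)\|_{\FF_T}\leq1/4$ for all $T\leq T_*$.
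Then $\Bz\mapsto\Bz-\CL^{-1}\Phi(\Bz)$ is a contraction of the closed unit ball of $\EE_T$.
Its fixed point has norm at most $1/2$, and $D\Phi$ is invertible there.

If $\Bz_1\in\EE_T$ is any solution, it agrees with this fixed point on $(0,t)$ whenever $\|\Bz_1\|_{\EE_t}\leq1$, and then $\|\Bz_1\|_{\EE_t}\leq1/2$.
This norm is continuous in $t$ and tends to $0$ as $t\to0$. Hence the two solutions agree on $(0,T)$.
\end{proof}

\subsection{Regularity}
Let $T=T_*/2$, and let $\ka$ be as in Theorem \ref{theo1}\,(3).
For the boundary data $\ga+s\ka$ we replace $\bar g$ by $\bar g+s\bar\ka$, where $\bar\ka$ is smooth, $\bar\ka^\top=\ka$, and $\bar\ka(0)=0$.
By Lemma \ref{lemm:nonlinear} and the implicit function theorem,
system \eqref{ext} with these data has a solution $(g,V,u)$ on $(0,2T)$ for small $|s|$, and this solution is smooth in $s$.
We suppress $s$ from the notation.

\begin{lemm}\label{lemm:reg}
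For small $|s|$, the pair $Z=(g-g_0,V)$ is smooth in $(s,t,x)$ on $(0,T]\times M$ and on $[0,T]\times(M\setminus\Si)$.
For all $i,j,l\geq0$,
\begin{equation}\label{weighted}
|\pa_s^l\pa_t^i\pa^jZ|\leq C_{i,j,l}\,t^{1-i-j/2-\ep}.
\end{equation}
\end{lemm}

\begin{proof}
{\bf Step 1.}
We first treat time derivatives and tangential derivatives by Angenent's parameter trick \cite{Ang90}.
Choose smooth vector fields $X_1,\dots,X_m$ tangent to $\Si$ with the following property:
on each patch of a finite cover of $M$ they include all coordinate fields, except $\pa_y$ in the boundary patches.
Let $\phi_\si$ be the time-one map of $\sum\si_iX_i$, and let $\pi=(c,s,\si)$ be close to $(1,0,0)$.

System \eqref{ext} is invariant under diffeomorphisms and parabolic scaling. Precisely,
\begin{equation*}
\big(c^{-1}\phi_\si^*g(ct),\ c\,\phi_\si^*V(ct),\ \phi_\si^*u(ct)\big)
\end{equation*}
solves \eqref{ext} on $(0,T)$ for the data $c^{-1}\phi_\si^*g_0$ and $c^{-1}\phi_\si^*(\ga+s\ka)(ct)$,
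with $\tn$ and $y$ taken from the new initial metric.
Transform $\bar g+s\bar\ka$ in the same way.
The system then takes the form $\Phi_\pi(\Bz_\pi)=0$, where $(\pi,\Bz)\mapsto\Phi_\pi(\Bz)\in\FF_T$ is smooth because the data are smooth.

The map $\pi\mapsto\Bz_\pi\in\EE_T$ is continuous, since dilations and pull-backs are strongly continuous.
By Lemma \ref{lemm:nonlinear} and the implicit function theorem, it is smooth near $(1,0,0)$.
Let $D$ be any product of $t\pa_t$, $\pa_s$, and coordinate derivatives other than $\pa_y$.
Differentiating with respect to $\pi$ at $c=1$, $\si=0$ shows that, on each patch,
$DZ$ is the restriction of an element of $\Ez_T$ that is bounded uniformly for small $|s|$.
In interior patches all spatial derivatives of $Z$ are thus continuous up to $t=0$, and the equations give smoothness there.

{\bf Step 2.}
We say that $f\in\CA^r$ if $|Df|\leq C_Dt^r$ for every $D$ as above.
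Then $\CA^r\CA^{r'}\subset\CA^{r+r'}$ and $\pa_t\CA^r\subset\CA^{r-1}$, and $\CA^0$ is stable under composition with smooth functions.
It suffices to show that
\begin{equation}\label{induct}
\pa^jZ\in\CA^{1-j/2-\ep}\qquad(j\geq0).
\end{equation}
By Step 1 and (H3), this holds for $j=0,1$, and for all $j$ in interior patches.

In a boundary patch we solve the first equation of \eqref{ext} for $\pa_y^2g$, and then the second for $\pa_y^2V$. This gives
\begin{equation*}
\pa_y^2Z=F(x,y,Z,\pa Z)\cdot(1,\pa_tZ,\pa_a\pa Z)
\end{equation*}
with a smooth matrix $F$.
Assume \eqref{induct} up to order $j+1$. For $i\leq j$ we then have
\begin{equation*}
\pa^i(Z,\pa Z)\in\CA^{-i/2},\qquad \pa^i(1,\pa_tZ,\pa_a\pa Z)\in\CA^{-i/2-\ep},
\end{equation*}
because $\ep<1/2$. Leibniz's rule gives $\pa^j\pa_y^2Z\in\CA^{-j/2-\ep}$.
Every other derivative of order $j+2$ is a tangential derivative of a derivative of order $j+1$.
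So \eqref{induct} holds up to order $j+2$.
\end{proof}

\section{Proof of Theorem \ref{theo1}}\label{sec:proof1}
\subsection{Recovery of the gauge condition}
Let $(g,V,u)$ be as in Lemma \ref{lemm:reg}, and set $U=W-V$.
This field is smooth for $t>0$ and continuous up to $t=0$, where it vanishes.
By \eqref{bianchi}, Lemma \ref{lemm:gauss}, and \eqref{ext},
\begin{equation*}
\left\{\begin{aligned}
&\pa_tU=\De U+\Ric(U) && \text{in $(0,T)\times M$,}\\
&U^\top=0,\qquad\ip{\nabla_\nu U}{\nu}=H\ip{U}{\nu} && \text{on $(0,T)\times\Si$.}
\end{aligned}\right.
\end{equation*}
The metrics $g(t)$ are uniformly positive definite and bounded in $C^1$, and $|\Ric|+|\dot g|\leq Ct^{-\ep}$ by \eqref{weighted}.
With the trace inequality we obtain
\begin{equation*}
\frac12\frac{d}{dt}\int_M|U|^2\leq-\int_M|\nabla U|^2+\int_\Si H\ip{U}{\nu}^2+Ct^{-\ep}\int_M|U|^2\leq Ct^{-\ep}\int_M|U|^2.
\end{equation*}
Gronwall's lemma gives $U=0$. Hence $W=V$, and in particular $W=0$ on $\Si$.

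\subsection{Construction of the Ricci flow}
From now on we write $\wh g$ for the metric just constructed, and reserve $g$ for the Ricci flow. Let
\begin{equation}\label{ode}
\pa_t\psi_t=-V(t)\circ\psi_t,\qquad\psi_0=\mathrm{id},\qquad g(t)=\psi_t^*\wh g(t).
\end{equation}
The field $V$ vanishes on $\Si$, and $\|V(t)\|_{C^3}\leq Ct^{-1/2-\ep}$ by \eqref{weighted}. This bound is integrable.
So $\psi_t$ is a $C^3$ diffeomorphism of $M$ that fixes $\Si$ pointwise, and $\psi_t$ and $\psi_t^{-1}$ are bounded in $C^3$.
It follows that $g\in E_T$, $g(0)=g_0$, $g^\top=\wh g^\top$, and
\begin{equation*}
\pa_tg=\psi_t^*(\pa_t\wh g-L_V\wh g)=-2\Ric(g).
\end{equation*}
Thus $g$ solves \eqref{RF}. It is smooth on $[0,T]\times(M\setminus\Si)$ by Lemma \ref{lemm:reg}.
With $\Psi=\psi_T^{-1}$, the map $\psi_t\circ\Psi$ is the flow of $-V$ from time $T$ to time $t$, and so it is smooth for $t>0$.
This proves assertion (2).

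For assertion (3), let $\psi'=\pa_s\psi$. In coordinates,
\begin{equation*}
\pa_t\psi'=-(\pa V\circ\psi)\psi'-(\pa_sV)\circ\psi,\qquad\psi'|_{t=0}=0,
\end{equation*}
whence $|\psi'|\leq Ct$. We differentiate this equation up to three times in space.
By \eqref{weighted}, the derivatives of $V$ and $\pa_sV$ of order at most three are $O(t^{-1/2-\ep})$.
The fourth derivatives of $V$ occur only with the undifferentiated factor $\psi'$, and $|\pa^4V||\psi'|\leq Ct^{-\ep}$.
By Gronwall's lemma, $\psi'$ is bounded in $C^3$.

Now $g_{ij}=(\wh g_{kl}\circ\psi)\,\pa_i\psi^k\pa_j\psi^l$. Hence $\pa_sg$ and $\pa\pa_sg$ are bounded, and
\begin{equation*}
|\pa^2\pa_sg|\leq C\big(1+|\pa^2\wh g|+|\pa^2\pa_s\wh g|+t|\pa^3\wh g|\big)\circ\psi.
\end{equation*}
The right-hand side is bounded in $L_p$, since $\wh g$ and $\pa_s\wh g$ are bounded in $E_T$ and $t|\pa^3\wh g|\leq C$.
Then $\pa_t\pa_sg=-2D\Ric_g(\pa_sg)$ is bounded in $L_p$ too.
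So $\pa_sg$ is bounded in $E_T$ for small $|s|$, which proves (3).

From now on $s=0$. After decreasing $T$, we have $\Pi(g(t))>0$ for $0\leq t\leq T$.

\subsection{Uniqueness}
We use the harmonic map heat flow, as Hamilton \cite{Ham95} did on closed manifolds.
The point is to check that it leads back to \eqref{ext} within the class $\EE_T$.

{\bf Step 1.}
Let $g\in E_{T'}$ be any solution of \eqref{RF}. Extend $(M,g_0)$ to a closed manifold.
The harmonic map heat flow from $g(t)$ to $g_0$ is
\begin{equation*}
\pa_tF=g^{ij}(\tn dF)_{ij}-dF(W(g)),\qquad F|_\Si=\mathrm{id},\qquad F|_{t=0}=\mathrm{id},
\end{equation*}
where the Hessian $\tn dF$ is formed with $g_0$ on both sides.
Writing $F(t,x)=\exp^{g_0}_xX(t,x)$ turns it into
\begin{equation}\label{hmhf}
\pa_tX-g^{ij}\tn_i\tn_jX=Q_1\big(x,X,\tn X,g^{-1},W(g)\big),\qquad X|_\Si=0,\quad X|_{t=0}=0,
\end{equation}
where $Q_1$ is smooth and $Q_1(x,0,0,g^{-1},0)=0$.
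The functions $g$ and $W(g)$ are H\"older continuous, and $W(g_0)=0$, so the compatibility conditions of orders zero and one hold.
Schauder theory \cite[Chapter IV]{LSU68} and a contraction argument give a solution $X\in C^{1+\al/2,2+\al}$ on some interval $[0,T'']$.
For small $T''$ the map $F(t)$ is $C^1$-close to the identity and fixes $\Si$, so it is a diffeomorphism of $M$.

{\bf Step 2.}
Since $\dot g=-2\Ric$, the identities \eqref{bianchi} give $\pa_tW(g)=-\dot g^{ij}S_{ij}\in L_p$.
Put $g=g_0$ and $X=0$ for $t<0$. Equation \eqref{hmhf} remains valid, and $\pa_tg^{-1},\pa_tW(g)\in L_p$ across $t=0$.
The backward difference quotients of $X$ in time therefore solve linear Dirichlet problems with zero initial and boundary data,
bounded lower-order coefficients, and right-hand sides bounded in $L_p$. Here we use that $\tn^2X$ is bounded.
By (H2), $\pa_tX\in\Ez_{T''}$. In particular $\pa_tX(t)$ is bounded in $C^1$.

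For fixed $t$, we read \eqref{hmhf} as an elliptic equation with leading coefficients bounded in $C^1$ and right-hand side in $W^1_p$.
Elliptic regularity \cite[Theorem 9.19]{GT01} gives
\begin{equation*}
\|X(t)\|_{W_p^3}\leq C\big(1+\|g(t)\|_{W_p^2}\big).
\end{equation*}
Consequently
\begin{equation*}
\wh g=(F^{-1})^*g\in E_{T''},\qquad V=-\pa_tF\circ F^{-1}\in\Ez_{T''},\qquad V|_\Si=0.
\end{equation*}

{\bf Step 3.}
The tension field of the identity map from $\wh g$ to $g_0$ is $-W(\wh g)$. Hence $V=W(\wh g)$.
Differentiating $g=F^*\wh g$ in time gives the first equation of \eqref{ext} for $\wh g$, and \eqref{bianchi} gives the second.
Define $u\in D_{T''}$ by the third equation. The fourth and the sixth lines are clear.
Since $\nabla V$ is continuous, Lemma \ref{lemm:gauss} gives the fifth equation, which also shows that $\pa_tu-k_0\in N_{T''}$.

Thus $(\wh g,V,u)$ is the unique solution of Lemma \ref{lemm:nonlinear}, and $F$ is the unique solution $\psi$ of \eqref{ode}.
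We conclude that any two solutions of \eqref{RF} with the same smooth data and $\Pi(g_0)>0$ agree for a short time.

{\bf Step 4.}
Let $g$ be the solution constructed above and $g'\in E_{T'}$ another one.
Let $[0,t_1]$ be the largest interval on which they agree. Then $t_1>0$ by Step 3.
If $t_1<T'$, then $\Psi^*g$ and $\Psi^*g'$ are solutions on $[t_1,T']$ with the same boundary data
and the same smooth initial metric, for which $\Pi>0$.
By Step 3 they agree beyond $t_1$, a contradiction. Theorem \ref{theo1} is proved. \qed

\section{Proof of Theorem \ref{theo2}}\label{sec:proof2}
We construct oscillatory approximate solutions of the adjoint problem, in the spirit of Lax \cite{Lax57}.
They decay forward in time, and this forces conditions on $\ka$.
All geometric objects now belong to the smooth flow $g(t)$. Inner products are extended bilinearly to complex tensors.

\subsection{The adjoint problem}
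Let $\De_L$ be the Lichnerowicz Laplacian. Then
\begin{equation*}
Ph:=-2D\Ric_g(h)=\De_Lh-L_{\beta h}g.
\end{equation*}
Let $\CH=\pa_t-\De_L$ on symmetric tensors and $\CH_1=\pa_t-\De-\Ric$ on vector fields.
From $PL_Xg=-2L_X\Ric$ and \eqref{bianchi} we get $\CH L_Xg=L_{\CH_1X}g$.
Taking formal adjoints in space-time, and regarding $\di\ph$ as a vector field, we obtain (cf.\ \cite{Car09})
\begin{equation}\label{commute}
\di\CH^*\ph=\CH_1^*\di\ph.
\end{equation}

\begin{lemm}\label{lemm:green}
Let $\ph$ be a smooth family of symmetric tensors that vanishes near $t=T$.
On $\Si$, set $q=\ph(\nu,\nu)$ and $\zeta=\ph(\nu,\cdot)^\top$, and assume that $\ph^\top=-q\ga$. Define
\begin{equation*}
B\ph=-(\nabla_\nu\ph)^\top+L_{\zeta^\sharp}\ga-(\di_\Si\zeta)\ga+2qA.
\end{equation*}
Then every solution $h\in E_T$ of \eqref{LRF} satisfies
\begin{equation*}
\Big|\int_0^T\!\!\int_\Si\ip{\ka}{B\ph}\Big|\leq C\big(\|\CH^*\ph\|_{L_\infty}+\|\di\ph\|_{L_\infty}\big)\|h\|_{E_T}.
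\end{equation*}
\end{lemm}

\begin{proof}
Pairing $\CH h+L_{\beta h}g=0$ with $\ph$ and integrating by parts gives
\begin{multline}\label{green}
\int_0^T\!\!\int_M\big(\ip{h}{\CH^*\ph}-2\ip{\beta h}{\di\ph}\big)\\
=\int_0^T\!\!\int_\Si\big(\ip{\nabla_\nu h}{\ph}-\ip{h}{\nabla_\nu\ph}-2\ph(\beta h,\nu)\big).
\end{multline}
For a symmetric tensor $h$, with $\eta=h(\nu,\cdot)^\top$ and $f=h(\nu,\nu)$, we have on $\Si$
\begin{align*}
(\di h)^\top&=(\nabla_\nu h)(\nu,\cdot)^\top+\di_\Si h^\top+H\eta+A\eta,\\
(\di h)(\nu)&=(\nabla_\nu h)(\nu,\nu)+\di_\Si\eta-\ip{A}{h^\top}+Hf.
\end{align*}
We insert these formulas into $\beta h$.
The terms with $\nabla_\nu h$ in \eqref{green} cancel because $\ph^\top=-q\ga$.
After integration by parts on $\Si$, the remaining boundary integrand is
\begin{multline*}
\ip{h^\top}{B\ph}-2\ip{\eta}{(\nabla_\nu\ph)(\nu,\cdot)^\top-dq+H\zeta+A\zeta}\\
-f\big((\nabla_\nu\ph)(\nu,\nu)+\di_\Si\zeta+2Hq\big).
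\end{multline*}
By the same formulas applied to $\ph$, this equals $\ip{\ka}{B\ph}-2\ip{\eta}{(\di\ph)^\top}-f\ip{\di\ph}{\nu}$.
The estimate follows.
\end{proof}

\subsection{Construction of oscillatory solutions}
Choose boundary coordinates such that $\xi=dx^1$ is a negative direction of $\Pi(g_0)$ on an open set of $\Si$.
Let $u_0\not\equiv0$ be a real smooth function with compact support in this set. On its support, the functions
\begin{equation*}
\rho(x)=|\xi|_{\ga(0)},\qquad\mu(x)=-\frac{2\Pi(g_0)(\xi,\xi)}{\rho(x)}
\end{equation*}
are bounded below by a positive constant.

\begin{lemm}\label{lemm:wkb}
Let $T\in(0,T_0]$ and $J\geq1$.
There are tensors $\ph_k$, $k\geq1$, that satisfy the assumptions of Lemma $\ref{lemm:green}$ and, uniformly as $k\to\infty$,
\begin{gather*}
|\CH^*\ph_k|+|\di\ph_k|=O(k^{-J}),\\
\tr_\ga B\ph_k=(n-2)\,k\rho\,u_0\,e^{ikx^1-k\mu t}+O(1).
\end{gather*}
\end{lemm}

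\begin{proof}
{\bf Step 1.}
Write $\ph=\te-\frac12(\tr\te)g$. This substitution is invertible because $n\geq3$.
We have $\di\ph=\beta\te$, and $\te^\top=0$ implies $\ph^\top=-q\ga$.
The equation $\CH^*\ph=0$ takes the form
\begin{equation*}
\CM\te:=\pa_t\te+\De_L\te+C_1\te=0,
\end{equation*}
where $C_1$ is an operator of order zero.

Let $\te^\top=0$. The linearization of \eqref{gauss} shows that $\La P\te+4\ip{\Pi}{A'\te}$ is of order zero in $\te$.
Since $\De_L\te=P\te+L_{\beta\te}g$, there is an operator $C_2$ of order zero such that, on $\Si$,
\begin{equation}\label{adjgauss}
\La\CM\te=\CG\te+\La L_{\beta\te}g,\qquad\CG\te:=(\pa_t\te)(\nu,\nu)-4\ip{\Pi}{A'\te}+C_2\te.
\end{equation}
As in Section \ref{sec:red}, we replace the normal part of the gauge condition with a dynamic one, and solve
\begin{equation}\label{adj}
\CM\te=0\ \text{ in $M$,}\qquad\te^\top=0,\quad(\beta\te)^\top=0,\quad\CG\te=0\ \text{ on $\Si$.}
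\end{equation}

{\bf Step 2.}
Let $\tau=kt$ and $Y=ky$.
Let $\CP$ consist of the products of $e^{-\mu\tau-\rho Y}$ with polynomials in $(\tau,Y)$
whose coefficients are smooth in $x$ and supported in the support of $u_0$.
We seek a formal series
\begin{equation*}
\te=e^{ikx^1}\sum_{j\geq0}k^{-j}\te_j(\tau,x,Y)
\end{equation*}
with components in $\CP$.
Differential operators act on such series through the Taylor expansions of their coefficients in $(t,y)=(\tau,Y)/k$.
This action respects composition and restriction to $y=0$.
Using \eqref{Aprime}, we see that \eqref{adj} amounts to the recursion
\begin{equation*}
\left\{\begin{aligned}
(\pa_Y^2-\rho^2)\te_j&=f_j && \text{for $Y>0$,}\\
\te_{j,ab}=0,\qquad\pa_Y\te_{j,ya}-\tfrac i2\xi_a\te_{j,yy}&=f'_{j,a} && \text{for $Y=0$,}\\
\pa_\tau\te_{j,yy}-4i\Pi^{ab}\xi_a\te_{j,yb}+2\Pi^{ab}\pa_Y\te_{j,ab}&=f''_j && \text{for $Y=0$.}
\end{aligned}\right.
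\end{equation*}
Here $\Pi=\Pi(g_0)$. The right-hand sides are elements of $\CP$, or their traces, determined by $\te_0,\dots,\te_{j-1}$, and they vanish for $j=0$.

The equation in $Y$ is solvable in $\CP$ with a prescribed Dirichlet or Neumann value.
So the first two lines determine $\te_j$ from $w_j=\te_{j,yy}|_{Y=0}$.
The part of $\te_j$ that depends on $w_j$ is given by \eqref{repr} with $\om=\rho$.
The third line therefore says that $\pa_\tau w_j+\mu w_j$ equals $e^{-\mu\tau}$ times a known polynomial in $\tau$,
and this equation has a solution of the same form. We start the recursion with
\begin{equation}\label{leading}
\te_{0,ab}=0,\qquad\te_{0,yy}=u_0e^{-\mu\tau-\rho Y},\qquad\te_{0,ya}=-\frac{i\xi_a}{2\rho}\te_{0,yy}.
\end{equation}

{\bf Step 3.}
By \eqref{commute}, \eqref{adjgauss}, and \eqref{lie}, the formal series $U=\beta\te$ satisfies $\CH_1^*U=0$,
together with $U^\top=0$ and $\ip{\nabla_\nu U}{\nu}=H\ip{U}{\nu}$ on $\Si$.
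If it had a first nonzero coefficient $U_*$, then $(\pa_Y^2-\rho^2)U_*=0$, with $U_*^a=0$ and $\pa_YU_*^y=0$ for $Y=0$.
Since $U_*$ decays in $Y$, this forces $U_*=0$. Hence $U=0$ as a formal series.

Truncate $\te$ after the term $j=J+2$, and multiply it by a fixed cut-off function of $(t,y)$
that equals $1$ near $(0,0)$ and vanishes near $t=T$ and outside the collar.
Let $\ph_k$ be the corresponding tensor $\ph$. The condition $\te^\top=0$ still holds exactly.
Elements of $\CP$ decay exponentially in $\tau+Y$.
Therefore the Taylor remainders and the cut-off errors in $\CH^*\ph_k$ and $\di\ph_k$ are $O(k^{-J})$.

Finally, put $w=u_0e^{ikx^1-k\mu t}$. Since $\nu=-\pa_y$ at $t=0$, formula \eqref{leading} gives on $\Si$, up to bounded errors,
\begin{equation*}
-(\nabla_\nu\ph_k)^\top=\tfrac12k\rho w\,\ga,\qquad
L_{\zeta^\sharp}\ga=-\frac{kw}{\rho}\,\xi\otimes\xi,\qquad
\di_\Si\zeta=-\tfrac12k\rho w.
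\end{equation*}
Thus $B\ph_k=kw(\rho\ga-\rho^{-1}\xi\otimes\xi)+O(1)$, and we take the trace.
\end{proof}

\subsection{Conclusion}
For integers $N\geq1/T_0$, let $\CK_N$ be the set of those $\ka\in\CK$ for which \eqref{LRF} has a solution with $\|h\|_{E_{1/N}}\leq N$.
This set is convex and symmetric, and it is closed by weak compactness.
Suppose that it has an interior point. Then it contains $\{\ka\in\CK\mid\|\ka\|_{C^m}\leq c\}$ for some $m$ and some $c>0$.

Take $\chi\in C_0^\infty((0,1))$ with $\chi\geq0$ and $\chi\not\equiv0$, and set
\begin{equation*}
\ka_k=k^{-m}e^{-ikx^1}\chi(kt)\,u_0(x)\,\ga(t).
\end{equation*}
The real and imaginary parts of $\ka_k$ lie in $\CK$ and are bounded in $C^m$.
By linearity, \eqref{LRF} with $\ka=\ka_k$ then has solutions that are bounded in $E_{1/N}$.
Lemmas \ref{lemm:green} and \ref{lemm:wkb} with $T=1/N$ and $J=m+1$ yield
\begin{equation*}
k^{-m}\Big((n-2)\int_0^1\!\!\int_\Si\chi(\tau)e^{-\mu\tau}\rho\,u_0^2\,dv_{\ga(0)}\,d\tau+O(k^{-1})\Big)=O(k^{-m-1}).
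\end{equation*}
This is impossible, because the integral is positive and $n\geq3$.

Hence every $\CK_N$ is nowhere dense.
If \eqref{LRF} is solvable on some time interval, then $\ka\in\CK_N$ for large $N$.
So assertion (1) holds on the residual set $\CK\setminus\bigcup_N\CK_N$.

Let $\ka$ belong to this set, and suppose that $s_i$ and $g^i$ as in assertion (2) exist.
Then $h_i=(g^i-g)/s_i$ is bounded in $\Ez_T$, and $h_i^\top=\ka$.
The Ricci tensor is affine in the second derivatives of the metric, so Taylor's formula and (H3) give
$\|\pa_th_i-Ph_i\|_{L_p}=O(|s_i|)$.
A weak limit point of $(h_i)$ therefore solves \eqref{LRF}, contrary to (1).
Theorem \ref{theo2} is proved. \qed

\end{document}
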